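\documentclass{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\begin{document}

\title{Invariant Measures for Reversible and Mean Zero Exclusion Processes in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find all invariant measures of the exclusion process on $\Z^d$, for every $d$, when the kernel has finite range, is uniformly irreducible, and has a reversible measure bounded away from $0$ and $\infty$. They are the mixtures of the reversible product measures. No translation invariance is required of the kernel or of the invariant measure. The same proof shows that every invariant measure is exchangeable when the kernel is an irreducible finite range random walk with mean zero. The main tool is a De Giorgi iteration for relative entropy, in which truncation is carried out through the stochastic order. On $\Z$, where infinite range and unbounded reversible measures can be allowed, we also remove the assumption of asymptotic translation invariance from a theorem of Jung.
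\end{abstract}

\section{Introduction}

Let $p(x,y)\ge0$ be jump rates on $\Z^d$ with bounded row and column sums. The exclusion process on $\{0,1\}^{\Z^d}$ has a generator which acts on local functions by
\[
\Omega F(\eta)=\sum_{x,y}p(x,y)\eta(x)[1-\eta(y)][F(\eta_{xy})-F(\eta)],
\]
where $\eta_{xy}$ is $\eta$ with the coordinates at $x$ and $y$ exchanged. Our general reference is Liggett(1985), cited as IPS. We write $S(t)$ for the semigroup, $\cI$ for the invariant probability measures, and $\cI_e$ for the extreme points of $\cI$. Given a positive function $\pi$ and $0\le c\le\infty$, let $\nu^c$ be the product measure with densities
\[
\rho_x(c)=\frac{c\pi(x)}{1+c\pi(x)}.
\]
These measures are invariant if $\pi(x)p(x,y)=\pi(y)p(y,x)$, and also if $\pi$ is constant and $p$ is doubly stochastic. We ask when there are no other extremal invariant measures.

For symmetric $p$, duality reduces this question to one about bounded harmonic functions (IPS, Section VIII.1). Without symmetry, and apart from the positive recurrent case, the complete answers we know of are one dimensional.
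\begin{enumerate}
\item[(a)] For an irreducible mean zero random walk on $\Z$, Liggett(1976) showed that $\cI_e$ consists of the homogeneous product measures. For nonzero mean see also Bramson, Liggett, and Mountford(2002).
\item[(b)] Theorem 1.1 of Jung(2003) treats irreducible reversible kernels on $\Z$ for which there are mean zero kernels $p_\pm$, with finite first moments, such that
\begin{equation}\label{jung}
\lim_{k\to\infty}\ \sum_{\pm x\ge0}\ \sum_{|z|\ge|x\mp k|}|p(x,x+z)-p_\pm(z)|=0 .
\end{equation}
Its conclusion is that
\begin{equation}\label{dich}
\cI_e=\begin{cases}\{\nu^c:0\le c\le\infty\}&\text{if }\sum_x\pi(x)/[1+\pi(x)]^2=\infty,\\ \{\nu^{(n)}\}&\text{otherwise.}\end{cases}
\end{equation}
In the second case $\nu^1$ lives on finite modifications of the indicator of $\{\pi>1\}$. The family $\{\nu^{(n)}\}$ consists of $\nu^1$ conditioned on the net number of added particles, together with the point masses on the empty and full configurations.
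\item[(c)] For nearest-neighbor kernels on $\Z$, Chayes and Liggett(2007) proved that invariant measures with zero flux are reversible, and gave conditions which force the flux to vanish. Amir, Bahadoran, Busani, and Saada(2021) treat processes on finitely many parallel lanes.
\end{enumerate}
These proofs count the discrepancies of a coupling which enter a long interval, and they depend on the boundary of an interval having bounded size. For random walks on $\Z^d$ with $d\ge2$, the translation invariant members of $\cI$ are known (IPS, Theorem VIII.3.9). Bramson and Liggett(2005) studied measures invariant under the translations orthogonal to some vector, and showed that they are exchangeable when that vector is orthogonal to the drift. They suspected that every extremal invariant measure has a symmetry of this kind, and left the classification open.

Our main result holds in every dimension and assumes no symmetry. Write $|x|=\max_i|x_i|$. A \emph{cycle} $\gamma$ is a cyclically ordered list $x_1,\dots,x_m$ of $m\ge2$ distinct sites, with edges $(x_1,x_2),\dots,(x_m,x_1)$. We call $p$ \emph{balanced} with respect to $\pi$ if the following hold for some integer $K$.
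\begin{enumerate}
\item[(A1)] $p\le K$, $p(x,y)=0$ when $|x-y|>K$, and $1/K\le\pi\le K$.
\item[(A2)] From each site to each of its nearest neighbors there is a path of at most $K$ steps, all of which have rate at least $1/K$.
\item[(A3)] There is a family of cycles with at most $K$ sites each, and weights $a_\gamma>0$, such that $\pi(x)p(x,y)=\sum_{\gamma\ni(x,y)}a_\gamma$ for $x\ne y$. On each of these cycles which has three or more sites, $\pi$ is constant.
\end{enumerate}

\begin{theorem}\label{main}
Let $d\ge1$ and let $p$ be a kernel on $\Z^d$ which is balanced with respect to $\pi$. Then $\cI_e=\{\nu^c:0\le c\le\infty\}$, and every invariant measure is a mixture of these measures.
\end{theorem}

\begin{corollary}\label{cor}
Let $d\ge1$.

(a) If (A1) and (A2) hold and $\pi(x)p(x,y)=\pi(y)p(y,x)$, then $\cI_e=\{\nu^c:0\le c\le\infty\}$. In particular every invariant measure is reversible.

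(b) If $p(x,y)=p(0,y-x)$ is irreducible, has finite range, and satisfies $\sum_z zp(0,z)=0$, then $\cI_e$ consists of the homogeneous product measures. In particular every invariant measure is exchangeable.
\end{corollary}

Part (a) extends Jung's conclusion to all dimensions, with no condition on the behavior of the kernel at infinity other than uniform bounds. It applies to every realization of the lattice gas with bounded site disorder studied by Faggionato and Martinelli(2003) and Quastel(2006). Part (b) settles the classification problem of Bramson and Liggett for finite range walks with mean zero.

The bounds on $\pi$ cannot simply be dropped. A nearest-neighbor walk with drift is reversible for an exponential $\pi$, yet the homogeneous product measures are invariant for it. Nor can (A2) be replaced by irreducibility. Symmetric rates on $\Z^3$ which are summable across one plane and constant elsewhere admit nonconstant bounded harmonic functions, and hence further invariant measures.

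For $d\ge2$ we do not treat infinite range or unbounded $\pi$. On $\Z$ both can be allowed, and a separate and much shorter argument gives a theorem which contains Jung's. For $k\in\Z$ put
\[
\alpha_k=\sum_{x\le k<y}|p(x,y)-p(y,x)|,\qquad
\beta_k(L)=\sum_{x\le k<y,\ y-x>L}[p(x,y)+p(y,x)].
\]

\begin{theorem}\label{line}
Let $p$ be an irreducible transition probability on $\Z$ with bounded column sums and a reversible measure $\pi$. Suppose that $G\subset\Z$ contains arbitrarily long intervals of positive integers and of negative integers, and that
\[
\lim_{k\in G,\,|k|\to\infty}\alpha_k=0,\qquad
\lim_{L\to\infty}\ \limsup_{k\in G,\,|k|\to\infty}\beta_k(L)=0 .
\]
Then (\ref{dich}) holds.
\end{theorem}

No limiting kernels are needed here, and $G$ may have density zero. For nearest-neighbor kernels, the criterion of Chayes and Liggett asks for less.

Theorem \ref{main} is a Liouville theorem, and our proof follows the plan of De Giorgi(1957) for elliptic equations. Relative entropy with respect to $\nu^c$ plays the part of the squared $L^2$ distance from a constant. The truncation $u\wedge c$ of a solution is replaced by a measure lying stochastically below both $\mu$ and $\nu^c$. Several ingredients come from earlier work. The study of entropy production in nested boxes is due to Holley and Stroock(1977), who used it for spin systems in dimensions one and two. Two block estimates go back to Guo, Papanicolaou, and Varadhan(1988). Lemma \ref{move} is a form of the moving particle lemma of Quastel and Yau (see Lemma 5.2 of Quastel(2006)), and block averages of long jump currents also appear in Quastel(2006). The decomposition of a mean zero walk into cycles is due to Xu; see Varadhan(1995). We prove the versions that we use.

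Sections \ref{ent} and \ref{loc} contain the entropy estimates. Section \ref{mean} shows that small entropy on a large scale implies stochastic domination. Section \ref{proof} produces the small entropy and proves Theorem \ref{main} and Corollary \ref{cor}. Theorem \ref{line} is proved in Section \ref{zsec}.

\section{Weighted relative entropy}\label{ent}

We assume (A1)--(A3) through Section \ref{proof}. The letter $C$ denotes constants depending only on $d$ and $K$. The level $c$ lies in $(0,1]$ unless we say otherwise. Constants written $C_c$ or $R_c$ may also depend on $c$, but they stay bounded on compact subsets of $(0,1]$. It will be important that $C$ does not depend on $c$. Note that
\[
c/C\le\rho_x(c)\le Kc,\qquad 1-\rho_x(c)\ge1/C,\qquad 1/C\le\rho_x'\le C\ \text{ on }[0,1].
\]
We write $\sigma\le\mu$ for the stochastic order, which is preserved by $S(t)$.

Let $h(q,\rho)=q\log\frac q\rho+(1-q)\log\frac{1-q}{1-\rho}$. We use the standard bounds
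\begin{equation}\label{hb}
\max\{2(q-\rho)^2,(\sqrt q-\sqrt\rho)^2\}\le h(q,\rho)\le\frac{(q-\rho)^2}{\rho(1-\rho)},
\end{equation}
and their consequence
\begin{equation}\label{hq}
(q-\rho_x(c))^2\le Cc\,h(q,\rho_x(c))\qquad\text{for }q\le4\rho_x(c).
\end{equation}
For $a,b\in[0,1]$ put $\Delta_c(a,b)=(a-b)^2/(a+b+c)$. This is increasing in $b$ for $b\ge a$, so
\begin{equation}\label{cut}
(a\wedge\rho-b\wedge\rho)^2\le Cc\,\Delta_c(a,b)\qquad\text{for }0\le\rho\le Kc .
\end{equation}

Let $B_n=\{x:|x|\le n\}$. Enumerate $\Z^d$ so that $|x|$ is nondecreasing, and let $\cF_x$ be generated by the coordinates at the sites preceding $x$. For a probability measure $\sigma$ put
\[
q_x=\sigma\{\eta(x)=1\mid\cF_x\},
\]
defined arbitrarily in $[0,1]$ on null atoms. For an integer $R\ge2$ let
\[
W(x)=e^{-|x|/R},\qquad w_n=e^{-n/R}-e^{-(n+1)/R}.
\]
Then $W(x)=\sum_{n\ge|x|}w_n$ and $\sum_xW(x)\le CR^d$. Write $\sigma_\Lambda$ for the marginal on $\Lambda$, and $H_n$ for the entropy of $\sigma_{B_n}$ relative to $\nu^c_{B_n}$. Define
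\begin{align*}
\cH_R(\sigma|c)&=\sum_{n\ge0}w_nH_n=\sum_xW(x)E^\sigma h(q_x,\rho_x(c)),\\
\cX_R(\sigma|c)&=c^{-1}\sum_xW(x)E^\sigma(q_x-\rho_x(c))^2 .
\end{align*}
The two expressions for $\cH_R$ agree by the chain rule. For $x,y$ in a finite set $\Lambda$ let
\[
D^\Lambda_{xy}=\sum_{\substack{\eta\in\{0,1\}^\Lambda\\ \eta(x)=1,\ \eta(y)=0}}
\left(\sqrt{\frac{\sigma_\Lambda(\eta)}{\pi(x)}}-\sqrt{\frac{\sigma_\Lambda(\eta_{xy})}{\pi(y)}}\right)^2 .
\]
This is symmetric in $x,y$. Since $(\sqrt a-\sqrt b)^2$ is convex and homogeneous of degree one, it is convex in $\sigma$ and increasing in $\Lambda$. Let $D_n$ be the sum of $D^{B_n}_{xy}$ over nearest-neighbor pairs in $B_n$, and put
\[
\cD_R(\sigma)=\sum_nw_nD_n .
\]
The series defining $\cH_R$, $\cX_R$ and $\cD_R$ converge uniformly in $\sigma$, so all three are weakly continuous. Also $\cH_R$ and $\cD_R$ are convex.

\begin{lemma}\label{trunc}
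(a) If $Y$ is a function of $\eta$ with at most $k$ values and $q^Y_x=E^\sigma[\eta(x)\mid\cF_x,Y]$, then $\sum_xE^\sigma(q_x^Y-q_x)^2\le\log k$.

(b) There is a probability measure $\sigma'$, which we call the truncation of $\sigma$ at level $c$, such that $\sigma'\le\sigma$, $\sigma'\le\nu^c$, and for every $R$,
\[
\cH_R(\sigma'|c)\le\sum_xW(x)E^\sigma h(q_x\wedge\rho_x(c),\rho_x(c))\le\frac Cc\sum_xW(x)E^\sigma(\rho_x(c)-q_x)_+^2 .
\]
\end{lemma}

\begin{proof}
By the chain rule, $\sum_xE^\sigma h(q^Y_x,q_x)$ is the mutual information of $Y$ and $\eta$, which is at most $\log k$. Now (a) follows from (\ref{hb}).

For (b), take independent uniform variables $\omega_x$ and generate $\eta\sim\sigma$ site by site, setting $\eta(x)=1\{\omega_x\le q_x\}$. Let $\sigma'$ be the law of $\zeta(x)=1\{\omega_x\le q_x\wedge\rho_x(c)\}$. It lies below $\sigma$ and $\nu^c$. The conditional probability that $\zeta(x)=1$, given the earlier coordinates of $\zeta$, is a conditional expectation of $q_x\wedge\rho_x(c)$. Apply Jensen's inequality and (\ref{hb}).
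\end{proof}

\begin{lemma}\label{move}
For distinct sites $z_0,\dots,z_k$ in $\Lambda$,
\[
D^\Lambda_{z_0z_k}\le K^4k\sum_{i=1}^kD^\Lambda_{z_{i-1}z_i}.
\]
\end{lemma}

\begin{proof}
Identify configurations with subsets of $\Lambda$. Put $m(A)=\prod_{x\in A}\pi(x)$ and $\varphi=\sqrt{\sigma_\Lambda/m}$, and abbreviate $\varphi_x=\varphi(A\cup\{x\})$ and $\varphi_{xy}=\varphi(A\cup\{x,y\})$. For distinct $x,y,z$,
\[
D^\Lambda_{xz}=\sum_{A\subset\Lambda\setminus\{x,y,z\}}m(A)\left[(\varphi_x-\varphi_z)^2+\pi(y)(\varphi_{xy}-\varphi_{yz})^2\right].
\]
Write $\varphi_x-\varphi_z=(\varphi_x-\varphi_y)+(\varphi_y-\varphi_z)$ and $\varphi_{xy}-\varphi_{yz}=(\varphi_{xz}-\varphi_{yz})+(\varphi_{xy}-\varphi_{xz})$. Minkowski's inequality gives
\[
\sqrt{D^\Lambda_{xz}}\le\sqrt{D^\Lambda_{xy}}+\sqrt{D^\Lambda_{yz}}\qquad\text{if }\pi(y)\le\pi(x)\wedge\pi(z).
\]
This holds for any function $\varphi$ and any positive weights. Keeping $\varphi$ fixed, raise $\pi(z_0)$ and $\pi(z_k)$ to $K$. Each form is multiplied by a factor between $1$ and $K^4$. With the new weights, insert the interior points of the path one at a time in decreasing order of weight, using the last display each time. This yields $\sqrt{D^\Lambda_{z_0z_k}}\le\sum_i\sqrt{D^\Lambda_{z_{i-1}z_i}}$ for the new weights, and the Cauchy--Schwarz inequality finishes the proof.
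\end{proof}

Put $\Lambda_x=B_{|x|+3R}$. For $s,s'\in B_{3R}$, apply the lemma to the translates of one shortest lattice path from $s$ to $s'$. We obtain
\begin{equation}\label{paths}
\sum_xW(x)D^{\Lambda_x}_{x+s,x+s'}\le e^3\sum_nw_n\sum_{|x|\le n-3R}D^{B_n}_{x+s,x+s'}\le C|s-s'|^2\cD_R(\sigma).
\end{equation}

We now bring in the dynamics. By (A3), $\Omega=\sum_\gamma\Omega_\gamma$, where $\Omega_\gamma$ has rate $a_\gamma/\pi(x)$ on each edge $(x,y)$ of $\gamma$. Each cycle has diameter at most $K^2$ and weight at most $K^2$, and at most $C$ cycles pass through a site. For finite $\Lambda\supset\gamma$, a \emph{sector} is a class of configurations on $\Lambda$ under permutations of the coordinates on $\gamma$.

On a sector, $\nu^c$ varies by a factor of at most $K^2$, and its restriction is stationary for $\Omega_\gamma$. For a cycle with two sites this is detailed balance. For a longer cycle, $\nu^c$ is constant on the sector, and every configuration has equally many edges of types $10$ and $01$. In particular $\nu^c\in\cI$, and this holds for all $0\le c\le\infty$.

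\begin{lemma}\label{entropy}
For $R\ge C$ and every $\sigma$, the measures $\sigma_t=\sigma S(t)$ satisfy
\[
\cH_R(\sigma_t|c)+\frac1C\int_0^t\cD_R(\sigma_s)\,ds\le\cH_R(\sigma|c)+\frac C{R^2}\int_0^t\cX_R(\sigma_s|c)\,ds .
\]
\end{lemma}

\begin{proof}
Write $\nu=\nu^c$. By continuity we may replace $\sigma$ by $(1-\epsilon)\sigma+\epsilon\nu$, so that all densities below are at least $\epsilon$ at all times. If $f_n$ is the density of $\sigma_t$ on $B_n$ with respect to $\nu$, then
\[
\frac{dH_n}{dt}=\sum_\gamma\int\Omega_\gamma\log f_n\,d\sigma_t .
\]
Only cycles meeting $B_n$ contribute. Put $D^\Lambda_\gamma=\sum_{(x,y)\in\gamma}D^\Lambda_{xy}$.

If $\gamma\subset B_n$, then $\log u\le2(\sqrt u-1)$ and the stationarity of $\nu$ for $\Omega_\gamma$ bound the contribution of $\gamma$ by $-a_\gamma D_\gamma^{B_n}$. After summing with the weights $w_n$, these terms give at most $-\cD^*$, where
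\[
\cD^*=\sum_nw_n\sum_{\gamma\subset B_n}a_\gamma D_\gamma^{B_n}.
\]
Every step of a path in (A2) lies on a cycle with $a_\gamma\ge1/C$. Lemma \ref{move} therefore bounds $D_n$ by $C$ times the inner sum at index $n+2K^2$. Hence $\cD_R\le C\cD^*$.

Now let $\gamma$ meet both $B_n$ and its complement. Let $f$ be the density on $\Lambda=B_n\cup\gamma$, and put $g=f/f_n$. On a sector $\Sigma$ define
\[
m=\min_\Sigma\sqrt f,\qquad s=\max_\Sigma\sqrt f-m,\qquad
\tau=\max_\Sigma\left\{|\sqrt f-\sqrt{f_n}|+\sqrt f\log_+g\right\}.
\]
We claim that
\begin{equation}\label{sector}
\sum_{\eta\in\Sigma}\nu(\eta)f(\eta)\,\Omega_\gamma\log f_n(\eta)\le Ca_\gamma\nu(\Sigma)\,s(s+\tau).
\end{equation}
If $s\ge m$, then $\sqrt f\le2s$ on $\Sigma$. So for $\eta,\eta'\in\Sigma$,
\[
f(\eta)\log\frac{f_n(\eta')}{f_n(\eta)}\le2\sqrt{f(\eta)f_n(\eta')}+f(\eta)\log g(\eta)\le4s(2s+\tau)+2s\tau .
\]
If $s<m$, stationarity lets us replace the factor $f(\eta)$ in (\ref{sector}) by $f(\eta)-m^2$, which lies in $[0,3ms]$. Where $g<1$ we have $\sqrt f\,|\log g|\le2(\sqrt{f_n}-\sqrt f)$, so $|\log g|\le2\tau/m$ throughout $\Sigma$. Thus $\log f_n=\log f-\log g$ oscillates by at most $(2s+4\tau)/m$. This proves (\ref{sector}) in both cases.

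Exchanges along $\gamma$ connect each sector, so $\sum_\Sigma\nu(\Sigma)s^2\le CD_\gamma^\Lambda$. Since $(\sqrt g-1)^2\le g\log g-g+1$, we also have
\[
\sum_\Sigma\nu(\Sigma)\tau^2\le CE^{\sigma_t}[\log g+\log_+^2g].
\]
Factor $g=\prod_{y\in\gamma\setminus B_n}g_y$ in the order of our enumeration. Here $g_y$ is the conditional probability of the value $\eta(y)$, given the coordinates on $B_n$ and on the earlier sites of $\gamma$, divided by its $\nu$-probability. All the conditioning sites precede $y$. By (\ref{hb}), the inequality $u\log_+^2u\le(u-1)^2$, and Jensen's inequality, both $E\log g_y$ and $E\log_+^2g_y$ are at most $Cc^{-1}E(q_y-\rho_y(c))^2$. As $\log_+^2g\le K\sum_y\log_+^2g_y$, the contribution of $\gamma$ is at most
\[
Ca_\gamma\left(D_\gamma^\Lambda+\sqrt{D_\gamma^\Lambda X_\gamma}\right),\qquad X_\gamma=c^{-1}\sum_{y\in\gamma}E^{\sigma_t}(q_y-\rho_y(c))^2 .
\]

Let $n_\gamma=\max_{y\in\gamma}|y|$ and $W_\gamma=e^{-n_\gamma/R}$. A given cycle crosses the boundary of $B_n$ for at most $K^2$ values of $n$. For those values, $\Lambda\subset B_{n_\gamma}$ and $w_n\le CW_\gamma/R$. Moreover
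\[
\sum_\gamma a_\gamma W_\gamma D_\gamma^{B_{n_\gamma}}\le\cD^*,\qquad\sum_\gamma a_\gamma W_\gamma X_\gamma\le C\cX_R .
\]
The boundary terms therefore total at most $CR^{-1}(\cD^*+\sqrt{\cD^*\cX_R})$. For $R\ge C$ this is at most $\frac12\cD^*+CR^{-2}\cX_R$. Integrating in time proves the lemma.
\end{proof}

\section{Local equilibrium}\label{loc}

In this section we compare $q_x$ with a quantity that is an increasing function of the configuration. For a finite set $Q$ let
\[
N_Q=\frac1{|Q|}\sum_{z\in Q}\frac{\eta(z)}{\sqrt{\pi(z)}},\qquad Z_Q=\frac1{|Q|}\sum_{z\in Q}\sqrt{\pi(z)}\,[1-\eta(z)].
\]
Then $K^{-1/2}\le N_Q+Z_Q\le K^{1/2}$, and $EN_Q=c\,EZ_Q$ under $\nu^c$.

Partition $\Z^d$ into cubes of side $\ell$, where $2\le\ell\le R$. For each cube $P$ choose an adjacent cube $Q$ with $\min_Q|z|>\max_P|x|$. This is possible by moving $P$ outward in a coordinate direction in which the maximum is attained. For $x\in P$ set $Q(x)=Q$ and
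\[
U(x)=N_{Q(x)}/Z_{Q(x)}\in[0,\infty],\qquad r_x=\rho_x(U(x)).
\]
Thus $Q(x)\subset x+B_{2\ell}$, all sites of $Q(x)$ come after $x$, and $U(x)$ is increasing in $\eta$. By Chebyshev's inequality, uniformly in $x$,
\begin{align}
\sigma\{U(x)>2c\}&\le C_c\ell^{-d}&&\text{if }\sigma\le\nu^c,\label{up}\\
\lim_{\ell\to\infty}E^\sigma(b-U(x))_+&=0&&\text{if }\sigma\ge\nu^b,\ 0\le b\le1.\label{down}
\end{align}

\begin{lemma}\label{blocks}
For every $\sigma$ and every $|y|\le R$,
\begin{align}
\sum_xW(x)E^\sigma\Delta_c(q_x,r_x)&\le C\ell^2\cD_R(\sigma)+C_c(R/\ell)^d\log\ell,\label{one}\\
\sum_xW(x)E^\sigma[U(x)\wedge c-U(x+y)\wedge c]^2&\le Cc(|y|+\ell)^2\cD_R(\sigma)+C_c(R/\ell)^d.\label{two}
\end{align}
\end{lemma}

\begin{proof}
We start with an integration by parts. For disjoint $Q,Q'\subset\Lambda$ put
\[
J=N_QZ_{Q'}-N_{Q'}Z_Q,\qquad T=N_QZ_{Q'}+N_{Q'}Z_Q,
\]
and let $\bar D$ be the average of $D^\Lambda_{zz'}$ over $z\in Q$, $z'\in Q'$. Suppose that $\psi$ depends on the coordinates in $\Lambda$ and changes by at most $\kappa$ under each such exchange $\eta\mapsto\eta_{zz'}$. Then
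\begin{equation}\label{parts}
|E\psi J|\le C\sqrt{\bar D\,E\psi^2T}+C\kappa .
\end{equation}
By averaging and Cauchy--Schwarz, it suffices to check this for $Q=\{z\}$, $Q'=\{z'\}$. In that case $E\psi J$ is $\sqrt{\pi(z)\pi(z')}$ times the sum, over $\eta$ with $\eta(z)=1$ and $\eta(z')=0$, of
\[
\psi u^2-\psi'v^2=(u-v)(\psi u+\psi'v)+(\psi-\psi')uv .
\]
Here $\psi'=\psi(\eta_{zz'})$, $u^2=\sigma_\Lambda(\eta)/\pi(z)$ and $v^2=\sigma_\Lambda(\eta_{zz'})/\pi(z')$. Cauchy--Schwarz gives (\ref{parts}).

To prove (\ref{two}), take $Q=Q(x)$, $Q'=Q(x+y)$ and $\Lambda=\Lambda_x$. If the cubes coincide there is nothing to estimate. Otherwise use $\psi=J/(T+c)$, for which $\kappa\le C_c\ell^{-d}$ and $E\psi^2T\le E\psi J$. Then (\ref{parts}) gives
\[
E\frac{J^2}{T+c}\le C\bar D+C_c\ell^{-d}.
\]
Let $v=N_Q/(N_Q+Z_Q)$ and define $v'$ in the same way from $Q'$. We have $|J|\ge|v-v'|/C$ and $T\le C(v+v')$. Since $U(x)=v/(1-v)$, inequality (\ref{cut}) with $\rho=c/(1+c)$ gives
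\[
[U(x)\wedge c-U(x+y)\wedge c]^2\le Cc\,\Delta_c(v,v')\le Cc\,\frac{J^2}{T+c}.
\]
Finally $\bar D\le\ell^{-2d}\sum_{s,s'\in B_{2\ell}}D^{\Lambda_x}_{x+s,x+y+s'}$, so (\ref{two}) follows from (\ref{paths}).

To prove (\ref{one}), take $Q=\{x\}$, $Q'=Q(x)$ and $\Lambda=\Lambda_x$, and write $N,Z$ for $N_{Q(x)},Z_{Q(x)}$. Let $\lambda=(Z+\pi(x)N)/\sqrt{\pi(x)}$, which lies between $1/C$ and $C$. Then
\[
J=\lambda(\eta(x)-r_x),\qquad T\le C(\eta(x)+r_x),
\]
and $\lambda$ and $r_x$ are Lipschitz functions of $(N,Z)$. Let $Y$ be $(N,Z)$ rounded to the grid of mesh $\ell^{-d}$, and put $\iota_x=E(q^Y_x-q_x)^2$. The same $Y$ serves all sites of a cube $P$, so Lemma \ref{trunc}(a) gives $\sum_{x\in P}\iota_x\le C\log\ell$.

Suppose $\Gamma$ is a function of $(q_x,N,Z)$ with Lipschitz constant at most $C_c$ in $(N,Z)$. It differs from $E[\Gamma\mid\cF_x,Y]$ by at most $C_c\ell^{-d}$, and so
\begin{equation}\label{info}
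|E\Gamma(\eta(x)-q_x)|\le\sqrt{\iota_xE\Gamma^2}+C_c\ell^{-d}.
\end{equation}
Now put
\[
\psi=\frac{q_x-r_x}{\lambda(q_x+r_x+c)},\qquad V=E\Delta_c(q_x,r_x).
\]
Exchanging $x$ with a site of $Q(x)$ leaves $q_x$ unchanged, so $\kappa\le C_c\ell^{-d}$. Also $|\psi|\le C$ and $E\psi^2(q_x+r_x+c)\le CV$. Apply (\ref{info}) to $\Gamma=\lambda\psi$ and to $\Gamma=\psi^2$. With $\delta=C_c(\iota_x+\ell^{-d})$ we get
\[
E\psi J=V+E\lambda\psi(\eta(x)-q_x)\ge V/2-\delta,\qquad E\psi^2T\le C(V+\delta).
\]
Hence (\ref{parts}) gives $V\le C(\bar D+\delta)$. Multiply by $W(x)$, sum over $x$, and use (\ref{paths}) and the bound on $\sum_{x\in P}\iota_x$.
\end{proof}

We can now eliminate $\cX_R$ from Lemma \ref{entropy}. Write
\[
A_R\sigma=R^{-2}\int_0^{R^2}\sigma S(t)\,dt .
\]

\begin{prop}\label{energy}
If $\sigma\le\nu^c$ and $R\ge R_c$, then
\begin{equation}\label{en1}
\cH_R(\sigma_t|c)+\frac1C\int_0^t\cD_R(\sigma_s)\,ds\le\cH_R(\sigma|c)+\frac C{R^2}\int_0^t[\cH_R(\sigma_s|c)+C_c\log R]\,ds,
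\end{equation}
and consequently
\begin{equation}\label{en2}
\cH_R(A_R\sigma|c)+R^2\cD_R(A_R\sigma)\le C\cH_R(\sigma|c)+C_c\log R .
\end{equation}
\end{prop}

\begin{proof}
If $q_x>4\rho_x(c)$ and $U(x)\le2c$, then $r_x\le2\rho_x(c)\le q_x/2$, so $(q_x-\rho_x(c))^2\le12\Delta_c(q_x,r_x)$. Combining this with (\ref{hq}), (\ref{up}) and (\ref{one}), we find that every measure below $\nu^c$ satisfies
\[
\cX_R\le C\cH_R+Cc^{-1}\ell^2\cD_R+C_c(R/\ell)^d\log\ell .
\]
This applies to each $\sigma_s$. Choose $\ell=\lfloor\epsilon\sqrt c\,R\rfloor$, with $\epsilon=\epsilon(d,K)$ so small that the middle term can be absorbed into the left side of Lemma \ref{entropy}. This gives (\ref{en1}). Gronwall's inequality and convexity give (\ref{en2}).
\end{proof}

\section{A mean value inequality}\label{mean}

Let $\cM$ be the class of nonnegative increasing continuous functions of $\eta$, and write $\mu(F)=\int F\,d\mu$. This section proves the following analogue of the local maximum estimate for elliptic equations.

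\begin{prop}\label{mvi}
There is an $\epsilon_0>0$, depending only on $d$ and $K$, with the following property. Let $\mu\in\cI$ and $0<c_0/2\le c_1<c_0\le1$. Suppose that for infinitely many powers $R$ of $2$ there is a probability measure $\sigma\le\nu^{c_0}$ such that $\mu(F)\ge\frac12\sigma(F)$ for all $F\in\cM$, and
\[
\cH_R(\sigma|c_0)\le\epsilon_0\frac{(c_0-c_1)^2}{c_0}R^d .
\]
Then $\mu(F)\ge\frac14\nu^{c_1}(F)$ for all $F\in\cM$. If $\mu\in\cI_e$, then $\mu\ge\nu^{c_1}$.
\end{prop}

The proof passes repeatedly from scale $R$ to scale $R/2$. Each step gives up a small random amount of the level and reduces the entropy per site by a fixed factor. Throughout the section $C_*$ denotes constants depending on $d$, $K$ and $c_0$.

\begin{lemma}\label{step}
There is an $M=M(d,K)$ such that the following holds. Let $c\in[c_1,c_0]$, let $\sigma\le\nu^c$, let $R\ge C_*$ be a power of $2$, and put $H=\cH_R(\sigma|c)$. Then there are finitely many weights $t_j>0$ with $\sum_jt_j\le1$, levels $b_j\in[c_1,c_0]$, and probability measures $\sigma_j\le\nu^{b_j}$ such that
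\begin{align}
(A_R\sigma)(F)&\ge\sum_jt_j\sigma_j(F)\qquad\text{for }F\in\cM,\label{s1}\\
\sum_jt_j\cH_{R/2}(\sigma_j|b_j)&\le2^{-d-2}H+C_*\log R,\label{s2}\\
\sum_jt_j(b_j-c_1)&\ge c-c_1-M\sqrt{c_0R^{-d}H}-C_*\sqrt{R^{-d}\log R}.\label{s3}
\end{align}
\end{lemma}

\begin{proof}
Take $\ell=\theta R$, where $1/\theta$ is a power of $2$, and let $L$ be a positive integer. We will choose $\theta$ and $L$ depending only on $d$ and $K$. All expectations, and the $q_x$, refer to $A_R\sigma$. By (\ref{en2}) and (\ref{one}),
\begin{equation}\label{both}
\begin{split}
\sum_xW(x)Eh(q_x,\rho_x(c))&\le CH+C_*\log R,\\
\sum_xW(x)E\Delta_c(q_x,r_x)&\le C\theta^2H+C_*\theta^{-d}\log R .
\end{split}
\end{equation}
Let $u=c\wedge\min_{x\in B_{LR}}U(x)$, and let $Y$ be $u$ rounded down to a multiple of $R^{-d}$. Let the $b_j$ be the values at least $c_1$ which $Y$ takes with positive probability, and let $t_j$ be their probabilities. Define $\sigma_j$ to be the truncation at level $b_j$ of $(A_R\sigma)(\,\cdot\mid Y=b_j)$. Then (\ref{s1}) is immediate.

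The weight at scale $R/2$ is $W^2$, and $b_j\ge c/2$. By the two parts of Lemma \ref{trunc}, the left side of (\ref{s2}) is at most
\[
\frac Cc\sum_xW(x)^2E(\rho_x(Y)-q_x^Y)_+^2\le\frac Cc\sum_xW(x)^2E(\rho_x(Y)-q_x)_+^2+C_*\log R .
\]
For $x\in B_{LR}$ we have $\rho_x(Y)\le r_x\wedge\rho_x(c)$, so (\ref{cut}) gives $(\rho_x(Y)-q_x)_+^2\le Cc\Delta_c(q_x,r_x)$. For other $x$ we use $W(x)^2\le e^{-L}W(x)$, and (\ref{hq}) gives $(\rho_x(Y)-q_x)_+^2\le Cc\,h(q_x,\rho_x(c))$. By (\ref{both}) the total is at most
\[
C(\theta^2+e^{-L})H+C_*\theta^{-d}\log R .
\]
Fix $\theta$ and $L$ so that $C(\theta^2+e^{-L})\le2^{-d-2}$. This proves (\ref{s2}).

The left side of (\ref{s3}) is at least $EY-c_1\ge c-c_1-E(c-u)-R^{-d}$. Since $U$ is constant on each cube,
\[
E(c-u)^2\le e^{L+1}\ell^{-d}\sum_xW(x)E(c-U(x))_+^2 .
\]
By (\ref{hq}) and (\ref{cut}),
\[
(c-U(x))_+^2\le C(\rho_x(c)-r_x)_+^2\le Cc\,[h(q_x,\rho_x(c))+\Delta_c(q_x,r_x)].
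\]
Now (\ref{both}) gives (\ref{s3}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{mvi}]
Call a finite family $(t_i,b_i,\sigma_i)$ a \emph{minorant} if $t_i>0$, $\sum t_i\le1$, $b_i\in[c_1,c_0]$, $\sigma_i\le\nu^{b_i}$, and $\mu(F)\ge\sum t_i\sigma_i(F)$ for all $F\in\cM$. Since $\mu$ is invariant and $S(t)$ preserves $\cM$, replacing each $\sigma_i$ by $A_R\sigma_i$ gives another minorant. So applying Lemma \ref{step} to each member of a minorant, and multiplying the weights, also gives a minorant.

Fix a large power $r$ of $2$, and take $R=2^nr$ as in the hypothesis. Start from the minorant $(\frac12,c_0,\sigma)$ and apply the lemma at the scales $R_k=2^{-k}R$, $0\le k<n$. For the minorant obtained after $k$ steps put
\[
e_k=R_k^{-d}\sum_it_i\cH_{R_k}(\sigma_i|b_i),\qquad m_k=\sum_it_i(b_i-c_1).
\]
By (\ref{s2}), (\ref{s3}) and Cauchy--Schwarz,
\[
e_{k+1}\le\tfrac14e_k+C_*R_k^{-d}\log R_k,\qquad m_{k+1}\ge m_k-M\sqrt{c_0e_k}-C_*\sqrt{R_k^{-d}\log R_k}.
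\]
The first inequality gives $\sum_{k\le n}\sqrt{e_k}\le2\sqrt{e_0}+C_*\sqrt{r^{-d}\log r}$. The second then gives
\[
m_n\ge\left(\tfrac12-2M\sqrt{\epsilon_0}\right)(c_0-c_1)-C_*\sqrt{r^{-d}\log r}.
\]
Take $\epsilon_0=(16M)^{-2}$. For large $r$ we get $m_n\ge(c_0-c_1)/4$, so the final minorant has $\sum t_i\ge1/4$.

The first inequality also gives $e_n\le4^{-n}e_0+C_*r^{-d}\log r$. With $r$ fixed, choose $R$ so large that $r^de_n\le C_*\log r$. Replace each final $\sigma_i$ by $A_r\sigma_i$. By (\ref{en2}) we obtain a minorant with
\begin{equation}\label{final}
\sum_it_i\ge\tfrac14,\qquad\sum_it_i\left[\cH_r(\sigma_i|b_i)+r^2\cD_r(\sigma_i)\right]\le C_*\log r .
\end{equation}

It remains to pass to a fixed box $B_k$. We claim that for any $\sigma$ and $c$, any $x\in B_k$, and $r>2k$,
\begin{equation}\label{site}
E^\sigma|q_x-\rho_x(c)|\le C\sqrt{r\cD_r(\sigma)}+C\sqrt{r^{-d}\cH_r(\sigma|c)} .
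\end{equation}
By (\ref{hb}) there is a $z\in B_r\setminus B_k$ with $E(q_z-\rho_z(c))^2\le Cr^{-d}\cH_r(\sigma|c)$. Apply (\ref{parts}) with $Q=\{x\}$, $Q'=\{z\}$, $\Lambda=B_r$ and $\psi=\operatorname{sgn}(q_x-\rho_x(c))$, for which $\kappa=0$. With Lemma \ref{move} this gives $|E\psi J|^2\le CrD_r\le Cr\cD_r(\sigma)$.

The function $J$ is affine in $\eta(z)$, and $z$ comes after $x$. In $E\psi J$ we may therefore replace $\eta(z)$ by $q_z$, and then by $\rho_z(c)$ at a cost of $CE|q_z-\rho_z(c)|$. After this replacement $J=\lambda(\eta(x)-\rho_x(c))$ for a constant $\lambda\ge1/C$. Since $E\psi(\eta(x)-\rho_x(c))=E|q_x-\rho_x(c)|$, we have (\ref{site}).

Coupling site by site shows that the total variation distance between $\sigma$ and $\nu^c$ on $B_k$ is at most $\sum_{x\in B_k}E^\sigma|q_x-\rho_x(c)|$. So if $F\in\cM$ depends only on $B_k$, then (\ref{final}) and (\ref{site}) give
\[
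\mu(F)\ge\sum_it_i\nu^{b_i}(F)-O\!\left(\sqrt{r^{-1}\log r}\right)\ge\tfrac14\nu^{c_1}(F)-O\!\left(\sqrt{r^{-1}\log r}\right).
\]
Let $r\to\infty$, and then approximate a general $F\in\cM$ uniformly by local ones. This proves the first assertion.

That assertion says that $\mu\ge\frac14\nu^{c_1}+\frac34\nu^0$. A monotone coupling therefore gives a decomposition $\mu=\frac14\mu'+\frac34\mu''$ into probability measures with $\mu'\ge\nu^{c_1}$. Take Ces\`aro limits of $\mu'S(t)$ and $\mu''S(t)$ along a common subsequence. The limits are invariant, they decompose $\mu$ in the same way, and the first dominates $\nu^{c_1}$. If $\mu$ is extremal, the first limit is $\mu$.
\end{proof}

\section{The balanced process on $\Z^d$}\label{proof}

We now verify the hypothesis of Proposition \ref{mvi} and prove Theorem \ref{main}. In this section $R$ is a power of $4$ and $\ell=\sqrt R$. Error terms $o(R^d)$ refer to $R\to\infty$ with all other parameters fixed.

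For any measures with $\cD_R=O(R^{d-2})$, inequality (\ref{one}) gives
\begin{equation}\label{replace}
\sum_xW(x)E(q_x-r_x)^2=o(R^d).
\end{equation}
For fixed $c$ the functions $h(\cdot,\rho_x(c))$ are bounded and equicontinuous. So for such measures we may replace $q_x$ by $r_x$ in $\cH_R$, and in the bounds of Lemma \ref{trunc}(b), at a cost of $o(R^d)$. This applies to every $\mu\in\cI$, because Lemma \ref{entropy} with $c=1$ gives $\cD_R(\mu)\le CR^{d-2}$.

The first lemma is a Caccioppoli inequality for $U\wedge c$. Its point is the factor $(c-b)^2$.

\begin{lemma}\label{cacc}
Let $\mu\in\cI$ and $\mu\ge\nu^b$, where $0\le b<c\le1$, and let $0<\theta\le1$. Then, uniformly in $|y|\le\theta R$,
\[
\sum_xW(x)E^\mu[U(x)\wedge c-U(x+y)\wedge c]^2\le C\theta^2(c-b)^2R^d+o(R^d).
\]
\end{lemma}

\begin{proof}
Write $\rho_x=\rho_x(c)$ and put
\[
\Phi=\sum_xW(x)E^\mu h(r_x\wedge\rho_x,\rho_x).
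\]
By (\ref{hb}) and (\ref{down}), $\Phi\le Cc^{-1}(c-b)^2R^d+o(R^d)$.

The set of probability measures lying below both $\mu$ and $\nu^c$ is compact and is preserved by $S(t)$. Let $\sigma$ minimize $\cH_R(\cdot|c)$ on this set. Comparison with the truncation of $\mu$ gives $\cH_R(\sigma|c)\le\Phi+o(R^d)$. Since $\cH_R(\sigma_t|c)\ge\cH_R(\sigma|c)$, dividing (\ref{en1}) by $t$ and letting $t\downarrow0$ gives
\[
R^2\cD_R(\sigma)\le Cc^{-1}(c-b)^2R^d+o(R^d).
\]
By (\ref{two}), the asserted inequality holds with $\sigma$ in place of $\mu$.

To transfer it to $\mu$, couple $\zeta\sim\sigma$ and $\eta\sim\mu$ so that $\zeta\le\eta$. Then $r_x(\zeta)\le r_x(\eta)$. The function $h(\cdot,\rho_x)$ has second derivative at least $4$ and has its minimum at $\rho_x$. Considering separately the cases $r_x(\eta)\le\rho_x$ and $r_x(\eta)>\rho_x$, we see that
\[
h(r_x(\zeta),\rho_x)-h(r_x(\eta)\wedge\rho_x,\rho_x)\ge2[r_x(\zeta)-r_x(\eta)\wedge\rho_x]^2 .
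\]
By (\ref{replace}) for $\sigma$, the $W$-weighted sum of the expectations of the left side is $\cH_R(\sigma|c)-\Phi+o(R^d)$, which is at most $o(R^d)$. Since $\rho_x'\ge1/C$ on $[0,1]$, it follows that
\[
\sum_xW(x)E[U(x)(\zeta)\wedge c-U(x)(\eta)\wedge c]^2=o(R^d).
\]
As $W(x)\le eW(x+y)$, the lemma follows from the triangle inequality.
\end{proof}

Let $\mathcal A_R$ be the event that $U(x)\ge1$ for at least half of the sites $x\in B_R$.

\begin{lemma}\label{raise}
Let $\mu\in\cI_e$ and $\mu\ge\nu^b$, where $0\le b<1$. If $\mu(\mathcal A_R)\ge1/2$ for infinitely many $R$, then $\mu\ge\nu^{c_1}$ for some $c_1>b$.
\end{lemma}

\begin{proof}
We consider only such $R$. Fix a positive integer $L$ and $0<\theta<1$, to be chosen at the end, and let $b_j=b+2^{-j}(1-b)$. The intervals $[b_{j+1},b_j)$ are disjoint, so for some $0\le j<\lceil\theta^{-2}\rceil$,
\begin{equation}\label{band}
\sum_xW(x)\mu\{b_{j+1}\le U(x)<b_j\}\le C\theta^2R^d .
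\end{equation}
Passing to a subsequence, we may assume that $j$ does not depend on $R$. Put $c_0=b_{j+1}$ and $\chi(x)=1\{U(x)<c_0\}$, and let
\[
\Psi(y)=\sum_xW(x)\mu\{\chi(x)\ne\chi(x+y)\}.
\]

Suppose $\chi(x)\ne\chi(x+y)$. Then either one of $U(x)$ and $U(x+y)$ lies in $[b_{j+1},b_j)$, or their truncations at $b_j$ differ by at least $(b_j-b)/2$. By (\ref{band}), Lemma \ref{cacc} with $c=b_j$, and Chebyshev's inequality, for large $R$ we have
\[
\Psi(y)\le C\theta^2R^d\qquad\text{for }|y|\le\theta R .
\]
Any $y\in B_{2LR}$ can be reached from $0$, within $B_{2LR}$, by $\lceil4L/\theta\rceil$ steps of size at most $\theta R$. Therefore $\Psi(y)\le CLe^{2L}\theta R^d$ for $y\in B_{2LR}$.

On $\mathcal A_R$, at least $R^d$ sites of $B_R$ have $\chi=0$, and each is within distance $2LR$ of every site of $B_{LR}$. Hence
\[
R^d\sum_{x\in B_{LR}}W(x)E^\mu[\chi(x);\mathcal A_R]\le\sum_{y\in B_{2LR}}\Psi(y).
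\]
Since $\sum_{|x|>LR}W(x)\le Ce^{-L/2}R^d$, we conclude that
\begin{equation}\label{small}
\sum_xW(x)E^\mu[\chi(x);\mathcal A_R]\le C\delta R^d,\qquad\delta=L^{d+1}e^{2L}\theta+e^{-L/2}.
\end{equation}

Let $\sigma$ be the truncation of $\mu(\,\cdot\mid\mathcal A_R)$ at level $c_0$. Then $\sigma\le\nu^{c_0}$ and $\mu(F)\ge\frac12\sigma(F)$ for $F\in\cM$. By Lemma \ref{trunc}, with $Y$ the indicator of $\mathcal A_R$, and by (\ref{replace}),
\[
\cH_R(\sigma|c_0)\le\frac C{c_0}\sum_xW(x)E^\mu[(\rho_x(c_0)-r_x)_+^2;\mathcal A_R]+o(R^d).
\]
Now $(\rho_x(c_0)-r_x)_+\le C(c_0-b)\chi(x)+C(b-U(x))_+$. So (\ref{down}) and (\ref{small}) give
\[
\cH_R(\sigma|c_0)\le C\delta\,\frac{(c_0-b)^2}{c_0}R^d+o(R^d).
\]
The constant $C$ does not depend on $L$, $\theta$ or $j$. Choose $L$ and then $\theta$ so that $C\delta<\epsilon_0/4$. Proposition \ref{mvi} now applies with $c_1=(b+c_0)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
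Let $\mu\in\cI_e$, and define, with $c$ ranging over $[0,\infty]$,
\[
c_-=\sup\{c:\mu\ge\nu^c\},\qquad c_+=\inf\{c:\mu\le\nu^c\}.
\]
By weak continuity $\nu^{c_-}\le\mu\le\nu^{c_+}$, so it suffices to rule out $c_-<c_+$. Suppose this inequality holds. Multiplying $\pi$ and the $a_\gamma$ by a constant, and enlarging $K$, we may assume that $c_-<1<c_+$. Lemma \ref{raise} and the definition of $c_-$ show that $\mu(\mathcal A_R)<1/2$ for all large $R$. So with probability at least $1/2$, we have $U\le1$ on at least half of $B_R$.

The holes $1-\eta$ form an exclusion process with kernel $p(y,x)$. This kernel is balanced with respect to $1/\pi$, after enlarging $K$: reverse each cycle and give it the weight $a_\gamma/[\pi(x)\pi(y)]$, where $(x,y)$ is any one of its edges. Passing to holes interchanges $N_Q$ and $Z_Q$, so it replaces $U$ by $1/U$. It also replaces the level $c$ by $1/c$. Lemma \ref{raise} therefore applies to the holes with $b=1/c_+$, and it gives $\mu\le\nu^c$ for some $c<c_+$. This is a contradiction.

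Thus $\cI_e$ is contained in the compact family $\{\nu^c\}$. By the Krein--Milman theorem, every invariant measure is a mixture of this family. Under $\nu^c$ we have $N_{B_n}/Z_{B_n}\to c$ almost surely, so a mixture determines its mixing measure. Hence each $\nu^c$ is extremal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (a), use the cycles $\{x,y\}$ with weights $\pi(x)p(x,y)$.

For (b), take $\pi\equiv1$. Conditions (A1) and (A2) are clear. Let $\mathcal Z$ be the finite set of $z\ne0$ with $p(0,z)>0$. The vector $(p(0,z))_{z\in\mathcal Z}$ lies in the rational polyhedral cone $\{n\ge0:\sum_zn_zz=0\}$, so it is a positive combination of finitely many integer vectors in this cone. For each such vector $n$, form a closed walk which takes the step $z$ exactly $n_z$ times. The translates of this walk together traverse each edge $(x,x+z)$ exactly $n_z$ times. Splitting the closed walks into cycles gives (A3).
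\end{proof}

\section{The asymptotically symmetric process on $\Z$}\label{zsec}

We no longer assume (A1)--(A3). The proof of Theorem \ref{line} uses the basic coupling, as in Liggett(1976) and Jung(2003). The change is that discrepancies are counted with a harmonic weight rather than over an interval.

\begin{proof}[Proof of Theorem \ref{line}]
Let $\tilde\nu$ be invariant for the basic coupling $(\eta_t,\xi_t)$. Put $v(x)=\tilde\nu\{\eta(x)<\xi(x)\}$, and let $\kappa(x,y)$ be the probability that $x$ and $y$ carry discrepancies of opposite signs. Let $s(x,y)=p(x,y)\wedge p(y,x)$. By reversibility, $s(x,y)>0$ whenever $p(x,y)>0$.

For finitely supported $\phi\ge0$, apply the coupled generator to $\sum_x\phi(x)1\{\eta(x)<\xi(x)\}$, splitting the rates as $s+(p-s)$. Under the rates $s$, a discrepancy at $x$ moves to $y$ at rate $s(x,y)$ if the configurations agree at $y$. It is destroyed at rate $2s(x,y)$ if $y$ carries the opposite sign. Each remaining transition on $\{x,y\}$ increases the sum by at most $|\phi(x)-\phi(y)|$. Invariance therefore gives
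\begin{multline}\label{count}
\sum_{x<y}s(x,y)[\phi(x)+\phi(y)]\kappa(x,y)\\
\le\sum_xv(x)\mathcal L\phi(x)+\sum_{x<y}|p(x,y)-p(y,x)|\,|\phi(x)-\phi(y)|,
\end{multline}
where $\mathcal L\phi(x)=\sum_ys(x,y)[\phi(y)-\phi(x)]$.

Choose $i+m\le0\le j$ so that $I=[i,i+m)\cup[j,j+m)$ is contained in $G$. Let $\phi$ minimize
\[
\mathcal E(\phi)=\sum_{x<y}s(x,y)[\phi(x)-\phi(y)]^2
\]
among functions equal to $1$ on $A=[i+m,j]$ and to $0$ outside $B=(i,j+m)$. Then $0\le\phi\le1$. Moreover $\mathcal L\phi\le0$ on $A$, $\mathcal L\phi=0$ on $B\setminus A$, and $\mathcal L\phi\ge0$ outside $B$. Summation by parts gives $\sum_{x\notin B}\mathcal L\phi(x)=\mathcal E(\phi)$. So the first term on the right of (\ref{count}) is at most $\mathcal E(\phi)$. The second is at most $\sum_{k\in I}\alpha_k$, because $\phi(x)\ne\phi(y)$ with $x<y$ forces $x\le k<y$ for some $k\in I$.

Compare $\phi$ with the function which interpolates linearly on $[i,i+m]$ and $[j,j+m]$. Separating jumps of length at most $L$ from longer ones gives
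\[
\mathcal E(\phi)\le2(m+L)\frac{L^2}{m^2}+2\max_{k\in I}\beta_k(L).
\]
Let $i\to-\infty$ and $j\to\infty$, then $m\to\infty$, and then $L\to\infty$. It follows from (\ref{count}) that $\kappa(x,y)=0$ whenever $p(x,y)>0$.

The rest is the argument which closes the proof of Theorem 1.1 of Jung(2003), and it uses only irreducibility and reversibility. Irreducibility shows that $\tilde\nu$ lives on ordered pairs. Hence any two members of $\cI_e$ are stochastically comparable (IPS, Section VIII.2). If the series in (\ref{dich}) diverges, every $\nu^c$ is extremal by Theorem 2.1 of Jung(2003), and a measure comparable with all members of this continuous family belongs to it. If the series converges, the $\nu^{(n)}$ are extremal, and an extremal measure other than the two point masses lies between two of the conditioned measures. It then lives on the same countable set of configurations as $\nu^1$, and so it is one of the $\nu^{(n)}$.
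\end{proof}

Finally we check that Theorem \ref{line} contains Jung's theorem. Assume (\ref{jung}). As Jung observes, $p_+$ must be symmetric. Otherwise its zero mean gives $z,z'>0$ with $p_+(z)>p_+(-z)$ and $p_+(z')<p_+(-z')$, and reversibility makes $\pi(x+zz')/\pi(x)$ both larger and smaller than $1$ for large $x$. The same holds for $p_-$.

Now sum $|p(x,y)-p_+(y-x)|$ over all jumps across the bond $(k,k+1)$. This sum tends to $0$ as $k\to\infty$. Indeed, the jumps from $x\ge0$ are covered by the condition on $p_+$ in (\ref{jung}). Those from $x<0$ are covered by the condition on $p_-$, up to an error of at most $\sum_{z>k}z[p_+(z)+p_-(z)]$. The same argument applies as $k\to-\infty$. Hence $\alpha_k\to0$ and
\[
\limsup_{|k|\to\infty}\beta_k(L)\le\max_\pm\sum_{|z|>L}|z|p_\pm(z),
\]
so the hypotheses of Theorem \ref{line} hold with $G=\Z$.

\end{document}
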